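# MULTIPLICITY IN $L^1$ FOR ERGODIC SYSTEMS

Claude

*Autonomous unpublished manuscript*

Thouvenot asked whether every ergodic dynamical system has an integrable function whose translates span a dense subspace of $L^1$. We show that the answer is no, even in zero entropy. There is a mixing system of zero entropy in which

(A) $\qquad \overline{\operatorname{span}}\,\{f_i\circ T^t : 1\le i\le d,\ t\in\mathbb Z\}\ne L^1\quad$ for all $d\ge1$ and all $f_1,\dots,f_d\in L^1$.

Every ergodic system of positive entropy satisfies (A) as well.

**1. Introduction.** A *system* $(X,T,\mu)$ is an invertible measure preserving map of a standard probability space. We consider the spaces $L^p$, $1\le p<\infty$, and the space $L^0$ of measurable functions with convergence in measure.

Functions $f_1,\dots,f_d\in L^p$ *generate* $L^p$ if their translates $f_i\circ T^t$, $t\in\mathbb Z$, span a dense subspace. The least such $d$ is the *$L^p$ multiplicity* $m_p(T)$, and $m_p(T)=\infty$ if no finite family generates. Clearly

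$$m_0(T)\le m_1(T)\le m_p(T)\qquad(p\ge1).$$

Our functions are real. Complex scalars change $m_p$ by a factor of at most 2, so they do not affect the results.

The number $m_2(T)$ is the maximal spectral multiplicity. It takes all values on ergodic systems; see the survey of Danilenko (2013). In $L^1$ there is no spectral theorem, and lower bounds are much harder to obtain. *Thouvenot's question* is whether $m_1(T)=1$ for every ergodic $T$, and in particular for Bernoulli shifts; see Iwanik (1991) and Kanigowski and Lemańczyk (2020).

The closest earlier results concern $p>1$. Iwanik (1991) treated ergodic group automorphisms, and Iwanik (1992) proved that positive entropy implies $m_p(T)=\infty$ for every $p>1$. Gaussian systems were studied by Iwanik and de Sam Lazaro (1991).

Two stronger forms of generation are known to force zero entropy. One is the approximate transitivity of Connes and Woods (1985), where only positive combinations are allowed. The other is finite generation of the continuous functions in the uniform norm, studied by Burguet and Shi (2024).

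We show that entropy is an obstruction in $L^1$ too, and that it is not the only one.

THEOREM 1. *There exists a mixing system of zero entropy with $m_1(T)=\infty$.*

THEOREM 2. *Every ergodic system of positive entropy has $m_0(T)=\infty$, and hence $m_1(T)=\infty$.*

Both theorems extend to all countably infinite amenable groups (Section 5).

Theorem 1 is the main result. Theorem 2 rests on a block version of a fact due to Malykhin (2024): independent random variables cannot be approximated in measure from a space of small dimension. That deduction is short and may have been noticed elsewhere. It relies on exponentially small probabilities, which are unavailable in zero entropy.

For Theorem 1 we use a term from Kupsa and Lacroix (2005). They prescribe the hitting times of a set by a *stamp*, a finite pattern of marked levels in a tower, and reach every possible asymptotic law as a weak limit of such finite models. We too prove everything on finite stamps and then take a weak limit. Our stamps, however, are sparse, signed and random, and they may overlap.

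Three ingredients are borrowed. Random spacings go back to Ornstein (1972), and Poisson superposition is the classical construction of infinitely divisible processes [Maruyama (1970)]. The walk with frozen coordinates in Section 4 is modeled on that of Lovett and Meka (2015).

OUTLINE OF THE PROOF OF THEOREM 1. If $d$ functions generate, then $n$ successive values of any $K$ functions stay close to a fixed subspace of $\mathbb R^{Kn}$ of dimension about $dn$. This is the dimension lemma. We therefore need a process whose words are far, in the $\ell^1$ norm, from every subspace $V$ of half the dimension.

We obtain it by adding up stamps. A stamp of order $k$ has $2^k$ marks but is described by $O(k^2)$ bits. The limit lemma deduces that the entropy is zero.

To bound the distance to $V$ from below, we construct a bounded vector orthogonal to $V$ and correlated with the word. The trimming lemma shows that the orthogonal projection of a stamp has bounded coordinates once some marks are erased. The freezing lemma adds up these projections while keeping the sum bounded.

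**2. Generating families, subspaces and positive entropy.** On $\mathbb R^N$ we use the usual unnormalized norms $\|\cdot\|_p$ and the associated distances $\operatorname{dist}_p$.

DIMENSION LEMMA. *Let $h_1,\dots,h_K$ be linear combinations of the functions $f_i\circ T^t$, $1\le i\le d$, $|t|\le R$, and let $E\subset\{0,\dots,n-1\}$. Then the vector $(h_c(T^tx))_{1\le c\le K,\,t\in E}$ lies in a subspace that does not depend on $x$ and has dimension at most $d(n+2R)$.*

PROOF. The vector is the image of $(f_i(T^tx))_{1\le i\le d,\,-R\le t<n+R}$ under a fixed linear map. $\square$

PROOF OF THEOREM 2. By Sinai (1964), an ergodic system has as a factor every Bernoulli shift of smaller entropy. So there is a two-valued function $\eta$, of mean 0 and variance 1, whose translates are independent.

Suppose that $f_1,\dots,f_d$ generate $L^0$. Choose $\ell$ with $K:=2^\ell-1\ge8d\ell$. Let $g_1,\dots,g_K$ be the products $\prod_{t\in D}\eta\circ T^t$ over the nonempty sets $D\subset\{0,\dots,\ell-1\}$, and let $C$ bound their absolute values. For $n\ge1$ put $N=Kn$ and

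$$G(x)=(g_c(T^{j\ell}x))_{1\le c\le K,\ 0\le j<n}\in\mathbb R^N.$$

The coordinates of $G$ are orthonormal functions, and they form $n$ independent blocks indexed by $j$.

We claim that there is $\gamma>0$, depending only on $C$, such that every subspace $W$ with $\dim W\le N/2$ satisfies

$$\mu\big(\operatorname{dist}_2(G,W)\le\sqrt N/4\big)\le e^{-\gamma n}.\tag{1}$$

Let $A$ be the set of possible values of $G$ within distance $\sqrt N/4$ of $W$. We may assume it is nonempty. Let $\delta$ be the least number of blocks in which $G$ differs from an element of $A$. Then

$$\operatorname{dist}_2(G,W)^2\le N/8+8C^2K\delta.$$

By orthonormality the left side has mean $N-\dim W\ge N/2$. Hence $\mathbb E\delta\ge3n/(64C^2)$.

Changing one block changes $\delta$ by at most 1. The bounded differences inequality [McDiarmid (1989)] therefore gives $\mu(\delta\le\mathbb E\delta-a)\le e^{-2a^2/n}$ for $a>0$. Taking $a=\mathbb E\delta$ proves (1).

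Fix $0<\varepsilon<1/4$ so small that

$$K\big(-\varepsilon\log\varepsilon-(1-\varepsilon)\log(1-\varepsilon)\big)\le\gamma/2.$$

There are then at most $e^{\gamma n/2}$ sets of at most $\varepsilon N$ coordinates. Choose linear combinations $h_c$ of translates of the $f_i$ with $\mu(|g_c-h_c|>1/4)\le\varepsilon/2$. By the dimension lemma, for large $n$ the vector $G'(x)=(h_c(T^{j\ell}x))_{c,j}$ lies in a fixed subspace $V$ with $\dim V\le2dn\ell\le N/4$.

Let $S$ be the set of coordinates where $G$ and $G'$ differ by more than $1/4$. By Markov's inequality, $|S|\le\varepsilon N$ with probability at least $1/2$. Moreover, $G$ is within distance $\sqrt N/4$ of $V+\mathbb R^S$. Applying (1) to each possible subspace $V+\mathbb R^S$ with $|S|\le\varepsilon N$, we get $1/2\le e^{-\gamma n/2}$. This is false for large $n$. $\square$

**3. Stamps and their weak limit.** For $l\ge1$ let $B_l=2^{10l}$ and $J_l=\{B_l,\dots,2B_l-1\}$.

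DEFINITION 1. A *stamp of order $r$* is a list

$$w=(s_0;\,b_1,s_1;\,\dots;\,b_r,s_r),\qquad s_l\in\{-1,1\},\quad b_l\in J_l.$$

It has one *mark* for each $j\in\{0,1\}^r$, with position $\sum_l j_lb_l$ and sign $s_0\prod_{l\ge1}s_l^{j_l}$. We write $w(t)$ for the sign of the mark at position $t$, with $w(t)=0$ if there is none. The set of stamps of order $r$ is denoted by $\mathcal W_r$.

Since $b_l>b_1+\dots+b_{l-1}$, the positions are distinct. They lie in $[0,4B_r)$.

Two marks $j\ne j'$ *split at level $l$* if $l$ is the largest index with $j_l\ne j'_l$. Exactly $2^{l-1}$ marks split from a given one at level $l$.

AN EXAMPLE. The stamp $(1;\,b_1,-1;\,b_2,1)$ marks the positions $0,\ b_1,\ b_2,\ b_1+b_2$ with the signs $+,-,+,-$. In general $w(t)$ is the coefficient of $z^t$ in $s_0\prod_l(1+s_lz^{b_l})$. One may picture a stamp as a tower whose marked levels are the hitting times of a set. The next order stacks two copies of this tower with a random gap.

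A *placement* is a pair $(u,w)\in\mathbb Z\times\mathcal W_r$, standing for the stamp $w$ translated by $u$. We give each placement the weight

$$\lambda_r=\frac1{2^r|\mathcal W_r|}.$$

Placements have the following three properties.

1. The placements marking a given site $t$ correspond bijectively to the pairs $(w,j)\in\mathcal W_r\times\{0,1\}^r$, where $j$ is the mark put at $t$. Their weights form the uniform probability on these pairs.
2. Suppose $j$ is put at $t$, and $j'$ splits from $j$ at level $l$. Then $j'$ is at distance less than $4B_l$ from $t$. When all other parameters are fixed, its location is an injective function of $b_l$.
3. When we average over $s_0,\dots,s_r$, the sign of each mark has mean zero, and so does the product of the signs of two distinct marks.

Let $\nu(u,w)$ be independent Poisson variables of mean $\lambda_r$, and set

$$\xi^r_t=\sum_{u,w}\nu(u,w)\,w(t-u),\qquad t\in\mathbb Z.$$

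This is a stationary integer-valued process. By properties 1 and 3, $\xi^r_t$ has mean 0 and variance 1. The laws of the $\xi^r$ on $\mathbb Z^{\mathbb Z}$ are therefore tight. We fix a subsequence along which they converge weakly to the law of a stationary process $\xi$.

LIMIT LEMMA. *The process $\xi$ is mixing and has zero entropy.*

PROOF. By properties 1 and 2, the placements marking two distinct sites $t,t'$ have total weight at most

$$\pi(t-t'):=\sum_{l\,:\,4B_l>|t-t'|}\frac{2^{l-1}}{B_l}.$$

This bound is independent of $r$ and tends to 0 as $|t-t'|\to\infty$.

Let $E,E'\subset\mathbb Z$ be finite and disjoint. If we discard the placements that mark both sets, the restrictions of $\xi^r$ to $E$ and $E'$ become independent. The probability that this changes anything is at most the total weight discarded. So events $A,A'$ depending on the coordinates in $E,E'$, respectively, satisfy

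$$|\mathbb P(A\cap A')-\mathbb P(A)\mathbb P(A')|\le3\sum_{t\in E,\ t'\in E'}\pi(t-t').$$

The inequality passes to the limit, and so $\xi$ is mixing.

Now let $r\ge k$. Fixing the digits $j_{k+1},\dots,j_r$ cuts a placement of order $r$ into $2^{r-k}$ placements of order $k$. Let $\nu'(u',w')$ count the occurrences of $(u',w')$ among all the pieces making up $\xi^r$. For each choice of these digits, exactly $|\mathcal W_r|/|\mathcal W_k|$ placements have $(u',w')$ as the corresponding piece. Hence

$$\mathbb E\,\nu'(u',w')=2^{r-k}\frac{|\mathcal W_r|}{|\mathcal W_k|}\lambda_r=\lambda_k.$$

A variable with values in $\{0,1,2,\dots\}$ and mean $\lambda\le1$ has entropy at most that of the geometric law with the same mean, namely

$$(1+\lambda)\log(1+\lambda)-\lambda\log\lambda\le\lambda\big(2+\log(1/\lambda)\big).$$

The word $\xi^r_0,\dots,\xi^r_{n-1}$ is determined by the $\nu'(u',w')$ with $-4B_k<u'<n$. Subadditivity of entropy gives

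$$H(\xi^r_0,\dots,\xi^r_{n-1})\le(n+4B_k)\,2^{-k}\big(2+\log(1/\lambda_k)\big).$$

By Fatou's lemma the same bound holds for $\xi$. Thus $\xi_0$ defines a generator of finite entropy, and the entropy of the process is at most $2^{-k}(2+\log(1/\lambda_k))$ for every $k$. Since $\log(1/\lambda_k)=O(k^2)$, the entropy is zero. $\square$

**4. Trimming and freezing.** Fix $r,K,n\ge1$, and put

$$I=\{1,\dots,K\}\times\{0,\dots,n-1\},\qquad N=Kn,\qquad\lambda=\lambda_r.$$

Let $\Xi\in\mathbb R^I$ list the values at times $0,\dots,n-1$ of $K$ independent copies of $\xi^r$.

A placement is now a triple $\omega=(c,u,w)$, whose marks lie in $\{c\}\times\mathbb Z$. Let $\Omega$ be the finite set of placements having a mark in $I$. We ignore marks outside $I$, and write $v(\omega)\in\{-1,0,1\}^I$ for the vector of signed marks of $\omega$. Then

$$\Xi=\sum_{\omega\in\Omega}\nu(\omega)v(\omega),$$

where the $\nu(\omega)$ are independent Poisson variables of mean $\lambda$.

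TRIMMING LEMMA. *For every orthogonal projection $\Pi$ of $\mathbb R^I$ there are vectors $z_\Pi(\omega)$, $\omega\in\Omega$, in the range of $\Pi$ such that*

$$\|z_\Pi(\omega)\|_\infty\le\frac32,\qquad\sum_\omega z_\Pi(\omega)=0,$$

$$\lambda\sum_\omega\|z_\Pi(\omega)\|_2^2\le N,\qquad\lambda\sum_\omega\langle z_\Pi(\omega),v(\omega)\rangle\ge\frac12\operatorname{tr}\Pi.$$

PROOF. Call two sites $i,i'\in I$ *$l$-linked* if there is $a\in I$ with

$$|\Pi_{ai}|>4^{-l}\quad\text{and}\quad|\Pi_{ai'}|>4^{-l}.$$

Each row and each column of $\Pi$ has Euclidean norm at most 1, so it has at most $16^l$ entries of modulus greater than $4^{-l}$. A given site is therefore $l$-linked to at most $2^{8l}$ sites.

Erase a mark of $\omega$ if, for some $l$, its site is $l$-linked to the site of a mark of $\omega$ that splits from it at level $l$. All erasures are made simultaneously. Let $v'(\omega)$ be the vector of surviving signed marks, and put

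$$z_\Pi(\omega)=\Pi v'(\omega).$$

Fix $a\in I$. If any marks survive, choose one whose site $i$ maximizes $|\Pi_{ai}|$. Suppose another surviving mark, at $i'$, splits from it at level $l$. Then $|\Pi_{ai'}|\le4^{-l}$, since otherwise $i$ and $i'$ would be $l$-linked. Consequently

$$|z_\Pi(\omega)_a|\le1+\sum_{l\ge1}2^{l-1}4^{-l}=\frac32.$$

The erasures do not depend on the signs. So changing $s_0$ changes $z_\Pi(\omega)$ into its opposite, which gives the second assertion. The third follows from $\|z_\Pi(\omega)\|_2\le\|v(\omega)\|_2$ and property 1.

For the last assertion, let $q_i$ be the total weight of the placements with a surviving mark at $i$. By property 1, $1-q_i$ is the probability that the mark put at $i$ is erased, for a uniform pair $(w,j)$. Fix $j$ and a mark $j'$ splitting from it at level $l$. By property 2, the probability that $j'$ falls on a site $l$-linked to $i$ is at most $2^{8l}/B_l=4^{-l}$. Hence

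$$1-q_i\le\sum_{l\ge1}2^{l-1}4^{-l}=\frac12.$$

By property 3, the off-diagonal terms of $\langle\Pi v'(\omega),v(\omega)\rangle$ cancel when we sum over the signs. Since $\Pi_{ii}\ge0$, we obtain

$$\lambda\sum_\omega\langle\Pi v'(\omega),v(\omega)\rangle=\sum_{i\in I}q_i\Pi_{ii}\ge\frac12\operatorname{tr}\Pi.\qquad\square$$

FREEZING LEMMA. *Every subspace $V\subset\mathbb R^I$ with $\dim V\le N/2$ satisfies*

$$\mathbb E\operatorname{dist}_1(\Xi,V)\ge\frac N{20}.\tag{2}$$

PROOF. Put $\Lambda=\lambda|\Omega|$. Let $\omega_1,\omega_2,\dots$ be independent and uniform in $\Omega$, and let $M$ be a Poisson variable of mean $\Lambda$ independent of them. Set $\Xi_m=v(\omega_1)+\dots+v(\omega_m)$. Then $\Xi_M$ has the law of $\Xi$.

We define vectors $Z_m\in V^\perp$, starting from $Z_0=0$. Given $Z_m$, let

$$S_m=\{i\in I:|Z_m(i)|>2\}$$

be the set of *frozen* sites. Let $\Pi_m$ be the orthogonal projection onto the space of vectors in $V^\perp$ that vanish on $S_m$, and put

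$$Z_{m+1}=Z_m+z_{\Pi_m}(\omega_{m+1}).$$

A frozen coordinate does not move. Any other coordinate has modulus at most 2 and moves by at most $3/2$. So $\|Z_m\|_\infty\le7/2$ for all $m$.

Given $\omega_1,\dots,\omega_m$, both increments $Z_{m+1}-Z_m$ and $\Xi_{m+1}-\Xi_m$ have mean zero. The trimming lemma therefore yields

$$\mathbb E\|Z_m\|_2^2\le\frac{mN}\Lambda,\qquad\mathbb E\langle Z_m,\Xi_m\rangle\ge\frac1{2\Lambda}\sum_{k=0}^{m-1}\mathbb E\operatorname{tr}\Pi_k.$$

We have $|S_k|\le\|Z_k\|_2^2/4$ and $\operatorname{tr}\Pi_k\ge N-\dim V-|S_k|$. Thus $\mathbb E\operatorname{tr}\Pi_k\ge N/2-kN/(4\Lambda)$, and

$$\mathbb E\langle Z_m,\Xi_m\rangle\ge\frac{mN}{4\Lambda}-\frac{m(m-1)N}{16\Lambda^2}.$$

Since $\mathbb EM=\Lambda$ and $\mathbb EM(M-1)=\Lambda^2$, it follows that $\mathbb E\langle Z_M,\Xi_M\rangle\ge3N/16$.

Finally, for every $y\in V$,

$$\langle Z_M,\Xi_M\rangle=\langle Z_M,\Xi_M-y\rangle\le\frac72\|\Xi_M-y\|_1.$$

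Hence $\mathbb E\operatorname{dist}_1(\Xi,V)\ge3N/56\ge N/20$. $\square$

**5. Conclusion of the proof.**

PROOF OF THEOREM 1. Let $(X,T,\mu)$ be the shift on countably many independent copies $\xi^{(1)},\xi^{(2)},\dots$ of $\xi$. Mixing and zero entropy are preserved by countable products, so by the limit lemma this system has both properties. Put $g_c=\xi^{(c)}_0\in L^1$.

Inequality (2) holds for every order $r$. The function $\operatorname{dist}_1(\cdot,V)$ is continuous and bounded by $\|\cdot\|_1$, and each coordinate of $\Xi$ has second moment 1. By uniform integrability, (2) passes to the weak limit. So for all $K,n\ge1$ and every subspace $V\subset\mathbb R^{Kn}$ with $\dim V\le Kn/2$,

$$\int\operatorname{dist}_1\big((g_c(T^tx))_{1\le c\le K,\ 0\le t<n},\,V\big)\,d\mu(x)\ge\frac{Kn}{20}.\tag{3}$$

Suppose that $f_1,\dots,f_d$ generate $L^1$, and take $K=4d$. For some $R\ge1$ there are linear combinations $h_1,\dots,h_K$ of the $f_i\circ T^t$, $|t|\le R$, with $\int|g_c-h_c|\,d\mu<1/20$.

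Let $n=2R$. By the dimension lemma, the vector $(h_c(T^tx))_{c,t}$ lies in a fixed subspace $V$ of dimension at most $2dn=Kn/2$. For this $V$ the left side of (3) is at most

$$n\sum_{c=1}^K\int|g_c-h_c|\,d\mu<\frac{Kn}{20},$$

a contradiction. $\square$

AMENABLE GROUPS. Let $\Gamma$ be a countably infinite amenable group. Then $\Gamma$ has a mixing action of zero entropy with $m_1=\infty$, and every free ergodic action of positive entropy has $m_0=\infty$. The proofs need only the following changes.

The translate of $f$ by $t$ is $f\circ t^{-1}$, and intervals are replaced by right Følner sets $F$. The bound in the dimension lemma becomes $d|FR|$ for a finite set $R\subset\Gamma$, which is eventually at most $2d|F|$.

For Theorem 1, put $P_0=\{e\}$. Inductively choose a set $J_l$ of $2^{10l}$ elements outside $P_{l-1}P_{l-1}^{-1}$, and put $P_l=(\{e\}\cup J_l)P_{l-1}$. A placement $(u,w)$ puts the mark $j$ at $ub_r^{j_r}\cdots b_1^{j_1}$. If $j$ is at $t$, a mark splitting from it at level $l$ is at $tq^{-1}b_l^{\pm1}q'$, where $q,q'\in P_{l-1}$ do not depend on $b_l$. So the marks are distinct, and property 2 holds with the finite set $tP_l^{-1}P_l$ in place of the interval around $t$. In the entropy estimate, $n+4B_k$ becomes $|FP_k^{-1}|$. Section 4 is unchanged.

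For Theorem 2, Sinai's theorem holds for free ergodic actions of $\Gamma$ by Ornstein and Weiss (1987). Fix a set $L\subset\Gamma$ of $\ell$ elements, where now $2^\ell-1\ge8d\ell^2$. Take as blocks a maximal disjoint family of sets $tL$, $t\in F$. There are $n\ge|F|/\ell^2$ of them, so again $\dim V\le2d|F|\le N/4$.

The coordinates of $\xi$ are uncorrelated, so the system of Theorem 1 has a Lebesgue component in its spectrum. We do not know whether an ergodic system with singular spectrum can have $m_1>1$, nor whether one of zero entropy can have $m_0>1$.
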